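# Lifting Finite Group Actions from K-theory to Kirchberg Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite groups $G$ for which every action of $G$ on the $K$-theory of a UCT Kirchberg algebra, fixing the class of the unit if there is one, is induced by an action on the algebra. This holds if and only if, for each prime $p$, a Sylow $p$-subgroup of $G$ is either cyclic or a copy of $C_p\times C_p$ on which its normalizer acts with determinant one. For every other finite group we construct a lattice that is not the $K$-theory of an action on any $C^*$-algebra. The proof rests on a study of which modules over an integral group ring lift to connective $K$-theory.

## Introduction

A *Kirchberg algebra* is a separable, nuclear, simple, purely infinite $C^*$-algebra. If it satisfies the universal coefficient theorem (UCT), then by the Kirchberg–Phillips theorem [17] every automorphism of its $K$-theory comes from an automorphism of the algebra. In the unital case the class of the unit is counted as part of the $K$-theory. The lifting problem asks whether the same is true of group actions.

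Benson, Kumjian and Phillips [3] gave a positive answer for the group of order two when the class of the unit is zero. Spielberg [18] treated all groups of prime order, and Katsura [12] all finite groups with cyclic Sylow subgroups. The last two proofs present a module by permutation modules. Katsura showed in [13] that this method applies to all modules only when the Sylow subgroups are cyclic. For an arbitrary finite group, modules satisfying a strong cohomological triviality condition are realized by Rokhlin actions [11]; see also [9]. No counterexample was known in [12], and the problem for finite groups is recorded as open in the discussion of [7, Question 9.12].

In this paper we determine exactly which finite groups always admit a lifting (Theorem 3.2). The class is larger than Katsura's: it contains $C_p\times C_p$, $A_4$ and $A_5$. It contains no noncyclic group of order $p^3$. For instance, the action of the quaternion group on the Hurwitz quaternions is not the $K$-theory of any action. It follows that the splitting problem of [12] also has a negative answer, and that there are finite group actions on dimension groups which do not lift to the corresponding simple AF algebras.

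The $K$-theory of an action is the homotopy of a $KU$-module with a group action. We work with these objects, and return to $C^*$-algebras by a theorem of Meyer [16]. For the positive result we keep the plan of [18] and [12], including the Eilenberg swindle: we find a two-term presentation of the module and realize its differential. The new ingredient is a family of lattices, obtained from the action of $C_p\times C_p$ on $\mathbb{CP}^{p-1}$, that supplements the permutation modules.

The negative result is related to Steenrod's problem on equivariant Moore spaces. The idea of testing a module against a cohomology operation is Carlsson's [6], and modules built from cohomology classes were used for that problem by Benson and Habegger [2]. Their obstructions do not carry over directly, since $K$-theory can be twisted by classes of degree three. It is this twisting that accounts for the determinant condition.

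Section 1 proves the existence theorem for modules. Section 2 constructs the lattices that do not lift. Section 3 applies both results to $C^*$-algebras. We do not consider infinite groups.

## 1. Lifting modules to connective K-theory

Throughout, $G$ is a finite group, a *module* is a $\mathbb ZG$-module, and a *lattice* is a module that is free of finite rank over $\mathbb Z$. We write $ku$ for connective complex $K$-theory and $u$ for the Bott element. A *$ku[G]$-module* is a bounded below $ku$-module spectrum $X$ with an action of $G$, that is, a functor from $BG$ to $ku$-modules. Its *reduction* $X/u=X\otimes_{ku}\mathbb Z$ lies in the derived category $D(\mathbb ZG)$.

**Definition 1.1.** The group $G$ is *admissible* if, for each prime $p$, a Sylow $p$-subgroup $S$ is cyclic, or else $S\cong C_p\times C_p$ and $N_G(S)$ acts on $S$ through $SL_2(\mathbb F_p)$.

**Definition 1.2.** A *lift* of a module $M$ is a $ku[G]$-module $X$ with an isomorphism $X/u\cong M$. Equivalently, it is the connective cover of a $KU$-module with $G$-action having $\pi_0=M$ and $\pi_1=0$.

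The goal of this section is the following theorem.

**Theorem 1.3.** *If $G$ is admissible, then every countable module $M$ has a lift $X$ such that every homomorphism $\mathbb Z\to M$ is the reduction of a map $ku\to X$.*

We first collect some standard facts. For $H\le G$ let $F^n(H;X)=\pi_{-n}X^{tH}$ denote Tate cohomology. There is an exact sequence
$$F^{n+2}(H;X)\xrightarrow{u}F^n(H;X)\to\hat H^n(H;X/u)\to F^{n+3}(H;X).\tag{1.1}$$
Following the last map by reduction gives an operator $d$ of degree three on $\hat H^*(H;X/u)$, the first differential of the Tate spectral sequence. It is natural in $X$, commutes with restriction and conjugation, and satisfies the Leibniz rule. For $X=ku$ it is the integral operation $Sq^3$, and it kills Chern classes.

Since $X$ is bounded below, $X^{tH}$ is $u$-complete. So (1.1) gives
$$d\text{ injective on }\hat H^{n+2i}(H;X/u)\text{ for all }i\ge0\ \Longrightarrow\ F^n(H;X)=0.\tag{1.2}$$
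If $X$ and $X'$ lift lattices $T$ and $T'$, then $X$ is dualizable and $X^\vee\otimes X'$ is connective. For $n\ge0$, the obstruction to lifting a class in $\operatorname{Ext}^n_G(T,T')$ therefore lies in $F^{n+3}(G;X^\vee\otimes X')$.

Let $I$ be the augmentation ideal. For $n\geq 0$ put $\mathbb Z(n)=(I^\vee)^{\otimes 2n}$ and $\mathbb Z(-n)=I^{\otimes2n}$. The fibre of $ku[G]\to ku$ lifts $I$, so these lattices have lifts $ku(n)$. We write $M(n)$ and $X(n)$ for the tensor products with them. This operation shifts Tate cohomology by $2n$.

Now let $E=C_p\times C_p$. The even part of $H^*(E;\mathbb Z)$ is $\mathbb Z[a,b]/(pa,pb)$, where $a$ and $b$ are first Chern classes. The odd part is $\chi\,\mathbb F_p[a,b]$, where $\chi$ has degree three. An automorphism of $E$ multiplies $\chi$ by its determinant. If $p=2$, then $d\chi=\chi^2=ab(a+b)$.

Let $\mathcal S$ be the stable category of $\mathbb Z$-free $E$-modules modulo projectives. It is triangulated and $\mathbb Z_{(p)}$-linear. Bounded complexes of lattices define objects of $\mathcal S$, and $N(1)\cong N[2]$. For $N\in\mathcal S$, let $\mathcal H^n(N)$ be the quasi-coherent sheaf on $\mathbb P^1=\operatorname{Proj}\mathbb F_p[a,b]$ associated with $\bigoplus_i\hat H^{n+2i}(E;N)$. Then $\mathcal H^{n+2}=\mathcal H^n(1)$, and
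$$\mathcal O=\mathcal H^0(\mathbb Z)\xrightarrow{\ \chi\ }\mathcal H^3(\mathbb Z)$$
is an isomorphism. The subgroups $C$ of order $p$ correspond to the rational points of $\mathbb P^1$. The sheaf $\mathcal H^n(\mathbb Z[E/C])$ is $\mathbb F_p$ at that point for even $n$, and is zero for odd $n$.

**Lemma 1.4.** *For $N\in\mathcal S$ there are exact sequences*
$$0\to H^1(\mathbb P^1,\mathcal H^{n-1}(N))\to\hat H^n(E;N)\to H^0(\mathbb P^1,\mathcal H^n(N))\to0.$$
*If all $\mathcal H^n(N)$ vanish, then $N=0$.*

*Proof.* The tensor product of the cones of $a$ and $b$ is the cochain complex of a torus on which $E$ acts freely, so it is zero in $\mathcal S$. Hence there is a triangle $N\to N[a^{-1}]\oplus N[b^{-1}]\to N[(ab)^{-1}]$, which gives the sequences. A $\mathbb Z$-free module over a $p$-group with vanishing Tate cohomology is projective [4, VI.8]. ∎

Let $V$ be the irreducible projective representation of $E$ with class $\chi\in H^3(E;\mathbb Z)=H^2(E;\mathbb T)$. It has dimension $p$. For $1\le j\le p$ put
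$$T_j=\tau_{\le 2j-2}\,C_*(\mathbb P(V);\mathbb Z),$$
and put $T_0=0$. Thus $T_1=\mathbb Z$, and there is a triangle $\mathbb Z(1)\to T_2\to\mathbb Z$ with connecting map $\pm\chi$.

**Lemma 1.5.** *The following hold in $\mathcal S$.*

1. *$T_p\cong\bigoplus_{|C|=p}\mathbb Z[E/C]$. The restriction of each $T_j$ to a subgroup of order $p$ is stably a sum of copies of $\mathbb Z$.*
2. *$T_j^\vee\cong T_j(1-j)$, and there are triangles $T_j(i)\to T_{i+j}\to T_i$ for $i+j\le p$.*
3. *For $1\le j<p$ we have $T_2\otimes T_j\cong T_{j+1}\oplus T_{j-1}(1)$. Hence there is a triangle*
$$T_j(1)\to T_{j+1}\oplus T_{j-1}(1)\to T_j\xrightarrow{\pm\chi}T_j[3].$$

*The maps in (2) and (3) are defined in $D(\mathbb Z_{(p)}E)$, with $(1)$ read as $[2]$.*

*Proof.* Each $C$ fixes $p$ points of $\mathbb P(V)$, which $E/C$ permutes simply transitively. The action is free elsewhere. This proves the first claim of (1). The second holds because $C$ has periodic cohomology, vanishing in odd degrees.

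Now localize at $p$. The diagonal of $\mathbb P(V)$ gives a map $T_j\to\operatorname{Sym}^{j-1}T_2$. On $H_{2k}$ it is multiplication by $\binom{j-1}{k}$, so it is an isomorphism. Multiplication by the $i$th power of $\mathbb Z[2]\to T_2$ gives the triangles in (2). Duality follows from $T_2^\vee\cong T_2[-2]$.

For (3), the case $j=1$ is trivial. Otherwise use the natural map
$$\operatorname{Sym}^jT_2\oplus(\Lambda^2T_2\otimes\operatorname{Sym}^{j-2}T_2)\to T_2\otimes\operatorname{Sym}^{j-1}T_2.$$
On homology it is the Clebsch–Gordan isomorphism, and $\Lambda^2T_2\cong\mathbb Z[2]$. ∎

**Lemma 1.6.** *Let $1\le i,j<p$. Then $\hat H^1(E;T_j^\vee\otimes T_i)=0$. The sheaf $\chi\mathcal H^0(T_j^\vee\otimes T_i)$ is zero if $i\ne j$, and is free on $\chi\cdot\mathrm{id}$ if $i=j$.*

*Proof.* We claim that for $k<p$ the map $\mathbb Z(k-1)\to T_k$ is an isomorphism on even sheaves, and $T_k\to\mathbb Z$ is an isomorphism on odd sheaves. Use induction and the triangle $\mathbb Z(k-1)\to T_k\to T_{k-1}$. Its connecting map on even sheaves is a unit multiple of $\chi$, hence an isomorphism. Moreover $\mathbb Z(k-1)\to T_k$ is injective on even sheaves, because its composite with the connecting map for $T_{k+1}$ is again a unit multiple of $\chi$. This proves the claim. Thus
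$$\mathcal H^0(T_k)=\mathcal O(k-1),\qquad\mathcal H^3(T_k)=\mathcal O,$$
and $\chi\mathcal H^0(T_k)=0$ for $1<k<p$.

Lattices have finite endomorphism rings in $\mathcal S$, so they satisfy the Krull–Schmidt theorem. The usual induction from Lemma 1.5(3) then gives, up to summands $\mathbb Z[E/C]$,
$$T_j^\vee\otimes T_i\cong\bigoplus_{l=\max(0,\,i+j-p)}^{\min(i,j)-1}T_{i+j-1-2l}(l+1-j).$$
Each summand $T_k(n)$ has $k<p$ and $n\le0\le n+k-1$. Its sheaves $\mathcal H^1=\mathcal O(n-1)$ and $\mathcal H^0=\mathcal O(n+k-1)$ have no $H^0$ and no $H^1$, respectively. Lemma 1.4 gives the first assertion.

A summand with $k=1$ occurs only if $i=j$, and it is then a single copy of $\mathbb Z$. Finally, $\chi\cdot\mathrm{id}$ has trace $j\chi\ne0$, so it generates the resulting copy of $\mathcal O$. ∎

The next result is the key to the presentation we need. For $p=2$ and finite rank it is close to the known description of coflasque lattices over the four-group; compare [15].

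**Proposition 1.7.** *Let $N$ be a countable $\mathbb Z$-free $E$-module with $\hat H^1(E;T_j^\vee\otimes N)=0$ for $1\le j\le p$. Then $N$ is isomorphic in $\mathcal S$ to a countable sum of objects $T_j$ and $T_j(-1)$ with $j<p$, and $\mathbb Z[E/C]$ with $|C|=p$.*

*Proof.* Write $\mathcal H_j^n(-)=\mathcal H^n(T_j^\vee\otimes-)$. Define functors
$$\mathcal D_j=\operatorname{im}(\chi\colon\mathcal H_j^0\to\mathcal H_j^3)\quad(j<p),\qquad\mathcal D_p=\operatorname{im}(\mathcal H_p^0\to\mathcal H_1^{2-2p}),$$
where the last map is induced by $\mathbb Z(p-1)\to T_p$. By Lemma 1.5 there are exact sequences
$$\mathcal H_{j+1}^2\oplus\mathcal H_{j-1}^0\to\mathcal H_j^0\to\mathcal D_j\to0,\tag{1.3}$$
with the first summand omitted when $j=p$.

The maps on the left are induced by maps $T_j(1)\to T_{j+1}$ and $T_j\to T_{j-1}$. A composite of $3p$ such maps has the form $T_j(m)\to T_i$ with $m\ge p$. It is zero in the derived category for degree reasons. Iterating (1.3), we conclude:

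$(*)$ *A map that is surjective on all $\mathcal D_j$ is surjective on all $\mathcal H_j^{\rm even}$.*

By hypothesis and Lemma 1.4, $H^0(\mathcal H_j^1(N))=0$ and $H^1(\mathcal H_j^0(N))=0$. For $j<p$ it follows that $H^0(\mathcal D_j(N)(-1))=0$ and $H^1(\mathcal D_j(N))=0$. The resolution of the diagonal of $\mathbb P^1$ now exhibits $\mathcal D_j(N)$ as an extension of a sum of copies of $\mathcal O(-1)$ by a sum of copies of $\mathcal O$. This extension splits.

The left term of (1.3) and its positive twists have no $H^1$. So the generators of the summands of $\mathcal D_j(N)$ lift to sections of $\mathcal H_j^0(N)$ and $\mathcal H_j^2(N)$. By Lemma 1.4 they lift further to maps $T_j\to N$ and $T_j(-1)\to N$. The sheaf $\mathcal D_p(N)$ is a sum of vector spaces at the rational points, and we lift bases of these to maps $\mathbb Z[E/C]\to N$. Let $\varphi\colon N_0\to N$ be the sum of all these maps.

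The map $\varphi$ is an isomorphism on every $\mathcal D_j$. This follows from Lemma 1.6 and three observations:

- $\mathcal D_j(\mathbb Z[E/C])=0$ for $j<p$, because the odd sheaves vanish.
- $\mathcal D_p(T_i)=0$ for $i<p$, because it is a torsion subsheaf of a line bundle.
- $\mathcal D_p(\mathbb Z[E/C])$ is supported at the point of $C$ and has dimension at most one.

Both $N_0$ and $N$ have $\mathcal H_p^{\rm odd}=0$. For any such object, Lemma 1.5(2) shows that $\mathcal H_j^{\rm odd}$ is naturally a quotient of $\mathcal H_{p-j}^{\rm even}$. Together with $(*)$, this shows that $\varphi$ is surjective on all $\mathcal H_j^n$.

If $N'$ is the fibre of $\varphi$, then $\mathcal H_j^n(N')\to\mathcal H_j^n(N_0)$ is therefore injective. Each $\mathcal D_j$ is a subfunctor of one of these functors, so $\mathcal D_j(N')$ embeds in the kernel of $\mathcal D_j(\varphi)$ and is zero. By $(*)$, the even sheaves of $N'$ vanish. Since $\mathcal H_p^{\rm odd}(N')=0$, so do the odd ones. Thus $N'=0$. ∎

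We next lift the $T_j$. Let $R$ be the connective $K$-theory of the matrix algebra $\operatorname{End}(V)$ with its action of $E$. It is an invertible lift of $\mathbb Z$, representing $K$-theory twisted by $\chi$. By [1], $d(1)=\pm\chi$ for this lift. Replacing $R$ by its dual if necessary, we take the sign to be positive. Tensoring with $R^{\otimes k}$ then changes $d$ to $d+k\chi$.

Put $Q_k=R^{\otimes k}(k)$ for $k\in\mathbb Z$. Multiplication by $\chi$ is injective in positive even degrees, so (1.2) gives
$$F^n(E;Q_l^\vee\otimes Q_k)=0\qquad(n\ge0\text{ even},\ 0<k-l<p).\tag{1.4}$$
Let $J=[i,i+j-1]$ be an interval of integers with $1\le j\le p$. A *$J$-lift* is a lift of a lattice stably isomorphic to $T_j(i)$ that has a filtration with quotients $Q_k$, one for each $k\in J$. The dual of a $J$-lift is a $(-J)$-lift. Automorphisms of $E$ of determinant one preserve $V$ up to equivalence, so they preserve the class of $J$-lifts.

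**Lemma 1.8.** *$J$-lifts exist. If $X$ is a $J$-lift, $X'$ is a $J'$-lift, and one interval contains the other, then $F^n(E;X^\vee\otimes X')=0$ for all odd $n\ge1$.*

*Proof.* If $j<p$, a $J$-lift can be extended by $Q_{i+j}$ to a lift of $T_{j+1}(i)$. Indeed, the obstruction to lifting the extension class lies in a group $F^4$, which vanishes by (1.4). Starting from $Q_i$, this proves existence.

For the second claim, duality allows us to assume $J\subseteq J'$. Extend $X'$ repeatedly to obtain a triangle $Y\to X''\to X'$, where $X''$ belongs to an interval of $p$ integers. By Lemma 1.5(1) and (1.2), $F^n(E;X^\vee\otimes X'')=0$. The object $X^\vee\otimes Y$ is filtered by objects $Q_l^\vee\otimes Q_k$ with $0<k-l<p$. Hence $F^{n+1}(E;X^\vee\otimes Y)=0$ by (1.4), and the claim follows. ∎

*Proof of Theorem 1.3.* For each noncyclic Sylow subgroup $E$, choose a $[0,j-1]$-lift for each $j<p$, and let $T_j$ now denote its reduction. Consider the following lattices, with their evident lifts:

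- (i) $\mathbb Z[G/H]$, with $H$ trivial or cyclic of prime power order;
- (ii) $\operatorname{Ind}_E^GT_j$;
- (iii) $\mathbb Z$;
- (iv) $\operatorname{Ind}_E^G(T_j(-1))$.

We need two facts. First, $\operatorname{Ext}^1_G(T,T')=0$ if $T$ has type (i) or (ii) and $T'$ has type (i), (ii) or (iii). Second, every homomorphism $T\to T'$ lifts if $T$ has type (i), (ii) or (iv) and $T'$ has any of the four types.

By the Mackey formula, the relevant groups $\hat H^1$ and $F^3$ are sums of terms over cyclic subgroups and over the subgroups $E$. Over a cyclic subgroup, all odd Tate cohomology in question vanishes, and (1.2) applies. Over $E$, admissibility ensures that conjugates of $J$-lifts are $J$-lifts. The terms then vanish by Lemma 1.6 and by Lemma 1.8 with $n=1,3,5$.

Let $P\to M$ be the sum of all homomorphisms to $M$ from lattices of types (i)–(iii). It is surjective, and $P$ is countable. Let $N$ be its kernel. The first fact gives $\operatorname{Ext}^1_G(T,N)=0$ for $T$ of type (i) or (ii).

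If a Sylow subgroup $S$ is cyclic, this says that $H^1(H;N)=0$ for all $H\le S$. Katsura [13] proved that a $\mathbb Z$-free module over a cyclic $p$-group with this property is a summand of a permutation module. If $S$ is not cyclic, Proposition 1.7 applies to $N|_S$. The indices of the Sylow subgroups have greatest common divisor one, so $N$ is a summand of $\bigoplus_S\operatorname{Ind}_S^GN$. Therefore $N$ is a summand of a countable sum $P'$ of lattices of types (i), (ii) and (iv).

Let $P''$ be the sum of countably many copies of $P'$. Then $N\oplus P''\cong P''$, and we obtain an exact sequence
$$0\to P''\to P\oplus P''\to M\to0.$$
Each lattice summand of $P''$ maps into a finite subsum, so the second fact lifts the first map. The cone $X$ of this lifted map is a lift of $M$. Every homomorphism $\mathbb Z\to M$ comes from a summand of $P$ of type (iii), and so it lifts. ∎

## 2. Lattices that do not lift

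**Theorem 2.1.** *If $G$ is not admissible, then some $G$-lattice has no lift.*

The proof is divided among Propositions 2.3, 2.5 and 2.7.

We begin with a construction. For a $P$-lattice $Y$ and $\zeta\in H^{2m+1}(P;Y)$ with $m\geq1$, let
$$0\to Y(m)\to Y_\zeta\to\mathbb Z\to0$$
be the corresponding extension. Suppose that $Z\le P$ is central of order $p$ and that $H^1(Z;Y)=0$. Applying $\Phi=\hat H^0(Z;-)$ gives an extension of $\mathbb F_p$ by $H^{2m}(Z;Y)$. Its class is the *leading term* of $\zeta$, that is, its image in the term $H^1(P/Z;H^{2m}(Z;Y))$ of the Lyndon–Hochschild–Serre spectral sequence.

The leading term vanishes if $\zeta$ is a multiple of a class of degree two inflated from $P/Z$. For $P=E$ and $\zeta=\chi f$, it vanishes exactly when $f$ vanishes at the point of $Z$.

Let $\omega$ be a primitive $p$th root of unity and put $\pi=\omega-1$. Call a $p$-dimensional module in characteristic $p$ *regular* if every nonidentity element of the acting group has a single Jordan block.

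**Lemma 2.2.** *Let $L$ be a lattice over $\mathbb Z_p[\omega][C_p\times C_p]$. Then $(L/\pi L)\otimes\bar{\mathbb F}_p$ is not the sum of a free module and a nonzero sum of regular modules.*

*Proof.* Suppose that it is. Make a finite unramified extension of scalars over which the decomposition is defined. Free summands lift and split off, so we may discard them. Let $g,h$ generate the group and put $s=g-1$. Then $L$ is free over the group ring of $\langle g\rangle$.

On a regular summand of the reduction, $h$ acts as $1+\lambda s+\cdots$. Here $\lambda\notin\mathbb F_p$, since otherwise $hg^{-\lambda}$ would not have a single block. So, in a suitable basis of $L$, the element $h$ is a matrix polynomial $1+\pi B+s\Lambda+O(s^2)$. Modulo $\pi$, the matrix $\Lambda$ is diagonal with no eigenvalue in $\mathbb F_p$.

Setting $g=\omega^j$ gives a matrix whose $p$th power is $1$ and which is congruent to $1+\pi(B+j\Lambda)$ modulo $\pi^2$. Hence, modulo $\pi$, we have $(B+j\Lambda)^p=B+j\Lambda$ for every $j\in\mathbb F_p$. It follows that
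$$(B+t\Lambda)^p-(B+t\Lambda)=(t^p-t)\Lambda^p$$
as polynomials in $t$. The coefficient of $t^{p-1}$ shows that $(\operatorname{ad}\Lambda)^{p-1}B$ commutes with $\Lambda$. As $\Lambda$ is semisimple, $B$ commutes with $\Lambda$. The cases $j=0,1$ now give $\Lambda^p=\Lambda$, a contradiction. ∎

**Proposition 2.3.** *Suppose that $G$ has a subgroup $P$ that is either the quaternion group $Q_8$ or a group of order $p^3$ and exponent $p$. Then some $G$-lattice has no lift.*

*Proof.* We first find a $P$-lattice $M_0$ with the following property. For every $Z\le P$ of order $p$, the cohomology $\hat H^*(Z;M_0)$ is concentrated in one parity, independent of $Z$. Moreover, in that parity it is, over $\bar{\mathbb F}_p$, a nonzero sum of regular $C_P(Z)/Z$-modules.

For $Q_8$, let $M_0$ be the Hurwitz order, with the action by left multiplication. The cohomology of the centre is $M_0/2M_0$, in odd degrees. Right multiplication by a cube root of unity makes this a plane over $\mathbb F_4$. Each of $i,j,k$ acts nontrivially on it, as required.

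Now let $P$ have exponent $p$. For every subgroup $E$ of order $p^2$, some $\zeta_E\in H^3(P;\mathbb Z)$ is nonzero on $E$. This is clear if $P$ is abelian. Otherwise $p$ is odd, and we use the central extension $\mathbb F_p^3\rtimes C_p$ of $P$ given by a single Jordan block. One of the subgroups $E$ has nonabelian preimage in it, and $\operatorname{Aut}(P)$ permutes these subgroups transitively.

Choose an order $\mathfrak o$ such that $\mathfrak o/p$ is a large finite field, and elements $\lambda_E\in\mathfrak o$ that are linearly independent modulo $p$. The class $\sum\lambda_E\zeta_E$ is nonzero on every $E$. It defines an extension $T$ of $\mathfrak o$ by $\mathfrak o(1)$ over $\mathfrak oP$. By the description of leading terms, every nonidentity element of $C_P(Z)/Z$ acts nontrivially on the $\mathfrak o/p$-plane $\hat H^0(Z;T)$.

Put $M_0=\operatorname{Sym}^{p-1}_{\mathfrak o}T$. Over $Z$, the lattice $T$ is $p$-adically a permutation lattice, and $\hat H^0(Z;-)$ preserves tensor products of such lattices. Therefore $H^1(Z;M_0)=0$ and $\hat H^0(Z;M_0)=\operatorname{Sym}^{p-1}\hat H^0(Z;T)$, which is regular.

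Let $M=\operatorname{Ind}_P^GM_0$, and fix a central subgroup $Z\le P$ of order $p$. By the Mackey formula, $\hat H^*(Z;M)$ is concentrated in one parity, say that of $n$. Consider the term of $\hat H^n(Z;M)$ indexed by $D=P\cap{}^gP$. It is zero if $Z\not\le D$, and it is free over $P/Z$ if $Z\le D\ne P$. If $D=P$, it is a nonzero sum of regular modules over $\bar{\mathbb F}_p$.

Suppose that $X$ lifts $M$. The ring $\pi_*ku^{tZ}$ is a Laurent polynomial ring over $\mathbb Z_p[\omega]$ on a first Chern class, and $u$ is a unit multiple of $\pi$. By (1.1) and (1.2), $L=F^n(Z;X)$ has no $\pi$-torsion and $L/\pi L=\hat H^n(Z;M)$. By completeness, $L$ is finitely generated. Since $Z$ is central, $P/Z\cong C_p\times C_p$ acts linearly on $L$. This contradicts Lemma 2.2. ∎

For the remaining odd primes we study $d$ near a closed point $x\in\mathbb P^1$. We use a linear form not vanishing at $x$ to identify stalks in degrees of the same parity.

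**Lemma 2.4.** *Let $X$ lift an $E$-lattice $M$. Let $\tilde f\in ku^{\rm even}(BE)$ be homogeneous and annihilated by a power of $u$, with reduction $f\ne0$ vanishing at $x$. Let $\tilde K$ be the cone of $\tilde f$, and put $K=\tilde K/u$.*

*Suppose that $\mathcal H^{\rm even}(M\otimes K)_x$ is free of rank $r$ over $\mathcal O_x/f$, and that $\chi$ maps it isomorphically onto the odd stalk. Write $d=\chi\Theta$ on the even stalk. If $\Theta$ is nilpotent, then $\mathcal H^{\rm even}(M)$ has generic rank at least $r$.*

*Proof.* The graded ring $ku^*(BE)$ is Noetherian, and the homotopy fixed point groups used below are finitely generated over it. Indeed, the $E_2$-terms of their spectral sequences are finitely generated over $\mathbb Z[u,a,b]$.

Localize homogeneously at $x$. This gives a Noetherian local ring $\Gamma$, and finitely generated $\Gamma$-modules $\mathcal F^{\rm even}$ and $\mathcal F^{\rm odd}$ satisfying (1.1). Lemma 1.8 gives $\mathcal F^{\rm odd}(ku)=0$, so $\Gamma/u=\mathcal O_x$. Write $\ell$ for length after localizing at the prime $(u)$. These lengths are finite, because $\tilde f$ is a unit there and hence $u$ is nilpotent.

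Put $X_k=X\otimes R^{\otimes k}$. For $0<k<p$, the differential of $X_k\otimes\tilde K$ on the even stalk is $\chi(\Theta+k)$, an isomorphism. By (1.1) and Nakayama's lemma, $\mathcal F^{\rm even}(X_k\otimes\tilde K)=0$. On $\mathcal F^{\rm odd}(X_k\otimes\tilde K)$, the natural map $\ker u\to\operatorname{coker}u$ is this differential. Another application of Nakayama's lemma shows that $u$ acts as zero. Thus
$$\mathcal F^{\rm odd}(X_k\otimes\tilde K)\cong(\mathcal O_x/f)^r.$$

The exact sequence for the cone now shows that $\mathcal F^{\rm even}(X_k)=0$, and that $\tilde f$ is injective on $\mathcal F^{\rm odd}(X_k)$ with cokernel $(\mathcal O_x/f)^r$. In particular $u$ is nilpotent on $\mathcal F^{\rm odd}(X_k)$, so this module is filtered by $\mathcal O_x$-modules. Comparing the lengths of the kernel and cokernel of $\tilde f$ along such a filtration gives $\ell\,\mathcal F^{\rm odd}(X_k)=r$.

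Tensor $X$ with a $[0,p-1]$-lift. The cohomology of the reduction is supported at the rational points, so the resulting modules $\mathcal F$ vanish at the prime $(u)$. Taking Euler characteristics along the filtration by the $Q_k$ gives
$$\ell\,\mathcal F^{\rm even}(X)-\ell\,\mathcal F^{\rm odd}(X)=r(p-1).$$
The same calculation applies to $X=ku$, with $r=1$ and $\Theta=0$. It gives $\ell\,\Gamma=p-1$, so $u^{p-1}=0$ at the prime $(u)$. Consequently
$$r(p-1)\le\ell\,\mathcal F^{\rm even}(X)\le(p-1)\,\ell\big(\mathcal F^{\rm even}(X)/u\big)\le(p-1)\operatorname{rank}\mathcal H^{\rm even}(M).\qquad∎$$

**Proposition 2.5.** *Suppose that the condition of Definition 1.1 fails at an odd prime $p$. Then some $G$-lattice has no lift.*

*Proof.* By Proposition 2.3 we may assume that $G$ has no subgroup of order $p^3$ and exponent $p$. A Sylow $p$-subgroup $S$ is noncyclic, so it has a normal subgroup $E\cong C_p\times C_p$. We shall choose a point $x$, a subgroup $H\ge E$, an $H$-lattice $Y$ with a lift that is trivial on $E$, and a class $\zeta\in\operatorname{Ext}_H^{\rm odd}(Y,Y)$ with $\zeta|_E\ne0$.

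*Case (a): $p$ does not divide $[C_G(E):E]$.* Take $H=G$ and $Y=\mathbb Z$. The restriction of $\operatorname{tr}_E^G(\chi f_0)$ to $E$ is
$$[C_G(E):E]\sum_{n\in N_G(E)/C_G(E)}n(\chi f_0).$$
Distinct automorphisms of the field $\mathbb F_p(a,b)$ are linearly independent, so this is nonzero for some homogeneous $f_0$. This provides $\zeta$.

We choose $x$ with the following property. If $\theta/w$ has degree three, where $\theta,w\in H^*(G;\mathbb Z)$, $w$ has even degree and $w(x)\ne0$, then $(\theta/w)|_E=\chi\varphi$ with $\varphi(x)=0$.

If $S=E$, some $n\in N_G(E)$ has determinant different from one. Take $x$ to be the closed point under a geometric fixed point of $n$. Invariance of $\chi\varphi$ under $n$ forces $\varphi(x)=0$.

Otherwise $S=\langle g\rangle\rtimes\langle h\rangle$ is the nonabelian group of order $p^3$ and exponent $p^2$, and $E=\langle g^p,h\rangle$. Let $x$ be the point of $Z=\langle g^p\rangle$. The norm of $\langle h\rangle$ on $H^{2m}(\langle g\rangle;\mathbb Z)=\mathbb Z/p^2$ is multiplication by $p$. So all $1$-cocycles take values in $p\mathbb Z/p^2$, and the map
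$$H^1(\langle h\rangle;H^{2m}(\langle g\rangle;\mathbb Z))\to H^1(\langle h\rangle;H^{2m}(Z;\mathbb Z))$$
is zero. By naturality of the spectral sequence, every odd class of $S$ restricts to a class on $E$ with zero leading term. Thus $x$ has the required property.

*Case (b): $p$ divides $[C_G(E):E]$.* Take $H=C_G(E)$ and any nonrational point $x$. All elements of order $p$ in $H$ lie in $E$. By Itô's theorem [10, IV.5.5], $H$ therefore has a normal $p$-complement $O$. Let $Y$ be the augmentation ideal of the nontrivial $p$-group $Q=H/OE$, with the lift inflated from $Q$.

The ideal $Y/p\subset\mathbb F_pQ$ has nonzero square, since $p$ is odd. Hence it has a nonzero endomorphism factoring through $\mathbb F_pQ$. Such an endomorphism is the norm of the reduction of some $\phi\in\operatorname{End}_{\mathbb Z}(Y)$. Then $\zeta=\operatorname{tr}_E^H(\chi\otimes\phi)$ is nonzero on $E$.

The module $Y/p$ has simple socle and dimension prime to $p$. So $\operatorname{End}_Q(Y/p)$ is local, and its radical $\mathfrak r$ consists of the elements of trace zero. The group $H$ contains a copy of $C_{p^2}\times C_p$ containing $E$. By the Künneth formula, all odd integral classes of that group restrict to zero on $E$. Taking traces, we see that every class in $\operatorname{Ext}_H^{\rm odd}(Y,Y)$ restricts into $\chi\,\mathbb F_p[a,b]\otimes\mathfrak r$.

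*The lattice.* The cohomology of $E$ is finite over the subring generated by the Chern classes of the regular representation of $G$. We can therefore choose homogeneous polynomials $\tilde f,\tilde w\in ku^*(BG)$ in these classes, of positive degree, whose reductions satisfy
$$f|_E\ne0,\qquad f(x)=0,\qquad w(x)\ne0.$$
Multiplying by one of the Chern classes, we arrange that $\tilde f|_E$ is divisible by $\prod_{\psi\ne1}c_1(\psi)$, the product being over the characters of $E$. Since $\prod_{\psi\ne1}(1-\psi)=0$ in the representation ring, a power of $u$ kills $\tilde f|_E$. After replacing $\tilde f$ by a power, we may assume that $f^2y=0$ implies $fy=0$ in $\operatorname{Ext}^*_H(Y,Y)$.

Let $0\to Y(m)\to M_0\to Y\to0$ have class $f^3\zeta$, and put $M=\operatorname{Ind}_H^GM_0$. In case (b), $E$ is the only subgroup of its type in $H$, and $N_G(E)$ preserves $Y$ up to isomorphism. The Mackey formula then writes $M|_H$ as a sum of extensions $M_i$ of the same form as $M_0$, and a lattice whose sheaves are supported at rational points. In case (a) there is just one summand $M_i=M$.

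Let $K_n$ be the cone of $f^n$. There are maps $K_3\to K_2\to K_1$, all lifting to $ku$. For each $i$ we have two even classes $\iota_i,\iota_i'\in\widehat{\operatorname{Ext}}{}^*_H(Y,M_i\otimes K_3)$. The first comes from the inclusion of $Y(m)$. The second lifts the map $Y\to Y\otimes K_3$, and exists because $f^3$ divides the extension class.

Over $E$ the lattice $Y$ is trivial. The components of these classes give a basis of $\mathcal H^*(M\otimes K_1)_x$ over $\mathcal O_x/f\oplus\chi\mathcal O_x/f$. Let $r$ be the number of basis elements. Since $f^3\zeta|_E\ne0$, the generic rank of $\mathcal H^{\rm even}(M)$ is less than $r$. By Lemma 2.4, it suffices to prove that $\Theta$ is nilpotent for any lift of $M$.

Invert $w$. By the choice of $f$, the image of $\widehat{\operatorname{Ext}}{}^*_H(Y,Y\otimes K_{n+1})$ in $\widehat{\operatorname{Ext}}{}^*_H(Y,Y\otimes K_n)$ comes from $\operatorname{Ext}^*_H(Y,Y)[w^{-1}]$. Apply this first to the quotient $Y$ of $M_i$ and then to the submodule $Y(m)$. We find that every odd class with coefficients in $M_i\otimes K_3$ becomes, in $M_i\otimes K_1$, a combination
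$$\iota_i\theta+\iota_i'\theta',\qquad\theta,\theta'\in\operatorname{Ext}_H^{\rm odd}(Y,Y)[w^{-1}].$$
This applies to the components of $d\iota_j$ and $d\iota_j'$. Hence the blocks of $\chi\Theta$ are restrictions of such classes $\theta$ and $\theta'$.

In case (b), all blocks of $\Theta$ therefore have coefficients in $\mathfrak r$, and $\Theta$ is nilpotent.

In case (a), $\Theta$ is a $2\times2$ matrix whose diagonal entries vanish at $x$. It is also triangular. Indeed, $\iota$ comes from $\hat H^{-2m}(G;M)$, so the coefficient of $\iota'$ in $d\iota$ comes from a global section of $\mathcal H^{3-2m}(\mathbb Z)=\mathcal O(-m)$, and is zero. Again $\Theta$ is nilpotent. ∎

At the prime two the obstruction passes to direct summands. Suppose that a $P$-lattice $M$ is a summand of a lattice having a lift. Compressing $d$ to this summand gives operators on $\hat H^*(H;M\otimes K)$, for $H\le P$ and for reductions $K$ of $ku[P]$-modules. We again call them $d$. They remain natural in the lift of $K$, commute with restriction and conjugation, and satisfy the Leibniz rule over $H^*(H;\mathbb Z)$.

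Let $E\le P$ be a four-group, and let $Z\le E$ have order two and correspond to the point $x$. Let $\psi$ be a character of $P$ whose restriction to $E$ has kernel $Z$. Put $b=c_1(\psi)$, and let $K_n$ be the cone of $b^n$, lifted using the Chern class in $ku$.

**Lemma 2.6.** *With $M$ as above, suppose that $M|_E$ is stably the sum of $\mathbb Z_{\chi b^n}$, with $n\ge2$, and some lattices $\mathbb Z(i)$. Write $d=\chi\Theta$ on $W=\mathcal H^{\rm even}(M\otimes K_1)_x$. Then $W$ has a basis $v_0,v_1,\dots$ in which $\Theta_{00}+\Theta_{11}=1$.*

*Proof.* First use $K_n$ in place of $K_1$. The stalk $\mathcal H^*(M\otimes K_n)_x$ is free over $\mathcal H^*(\mathbb Z)_x/b^n$ on even classes $v_i$. Here $v_0$ comes from the submodule of $\mathbb Z_{\chi b^n}$ and $v_1$ from its quotient.

Let $\beta$ be induced by $K_n\to\mathbb Z[1-2n]\to K_n[1-2n]$. This map lifts, so $\beta$ commutes with $d$. Dividing the extension class by $b^n$ gives $\beta v_1=\chi v_0$, while $\beta v_i=0$ for $i\ne1$. Since $d\chi=\chi^2$,
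$$d\beta v_1=\chi^2(v_0+\Theta v_0),\qquad\beta dv_1=\chi^2\Theta_{11}v_0.$$
Thus $\chi^2(1+\Theta_{00}+\Theta_{11})=0$ in $\mathcal O_x/b^n$. The form $\chi^2=ab(a+b)$ has a simple zero at $x$, and $n\ge2$. So the second factor vanishes at $x$. Now apply the map $K_n\to K_1$. ∎

**Proposition 2.7.** *If $G$ contains the dihedral group $D_8$ of order eight or the group $C_4\times C_2$, then some $G$-lattice has no lift.*

*Proof.* Call this subgroup $P$. We construct a $P$-lattice $M$ that is not a summand of any lattice having a lift. Then $\operatorname{Ind}_P^GM$ has no lift.

In both cases $E$ has index two in $P$, and $Z$ will be central. Let $e\in H^1(P;\mathbb Z_-)$ be the class of
$$0\to\mathbb Z_-\to\mathbb Z[P/E]\to\mathbb Z\to0.$$
The complex $K_1$ is the cochain complex of the unit circle of $\psi$. If $h$ generates $E/Z$, its cell structure gives a long exact sequence
$$\cdots\to\hat H^i(E;M\otimes K_1)\to\hat H^i(Z;M)\xrightarrow{h-1}\hat H^i(Z;M)\to\cdots.\tag{2.1}$$
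In our examples $H^1(Z;M)=0$ and $h$ acts trivially on $\Phi(M)$. Hence $W\cong\Phi(M)$.

Let $P=D_8$, with centre $Z$ and four-subgroups $E$ and $E'$. Take $\psi$ with kernel $E'$, and choose $g\in E'\setminus Z$. Let $w$ be the second Chern class of the irreducible two-dimensional representation. Choose $a\in H^2(E;\mathbb Z)$ nonzero on $Z$, so that $ga=a+b$. Put
$$\zeta=w^2e+b^2\operatorname{tr}_E^P(\chi a)\in H^9(P;\mathbb Z_-),\qquad M=(\mathbb Z_-)_\zeta.$$
Then $\zeta|_E=\chi b^3$ has zero leading term, while $\zeta|_{E'}=w^2e$ has nonzero leading term. So $W$ is a plane on which $g$ acts as a nontrivial involution. If $M$ were a summand of a lattice having a lift, $\Theta$ would commute with $g$. It would then lie in $\mathbb F_2[g]$ and have trace zero, contrary to Lemma 2.6.

Let $P=\langle g\rangle\times Z$, with $g$ of order four, and let $\psi$ have kernel $Z$. Put $Y=(\mathbb Z_-)_{be}$. There is a map $j\colon\mathbb Z[P/E]\to Y$ in the stable category that is multiplication by $b$ on $\mathbb Z_-$ and the identity on the quotient $\mathbb Z$. Let $\theta\in H^3(P;\mathbb Z[P/E])$ correspond to $\chi$ under Shapiro's lemma, and put $M=Y_{b\,j_*\theta}$.

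The lattice $Y|_E$ splits, and $\theta|_E=\chi\otimes(1-g)$ comes from $\mathbb Z_-$. Therefore $M|_E$ is stably $\mathbb Z_{\chi b^2}\oplus\mathbb Z(2)$, and Lemma 2.6 would give $\Theta\ne0$.

On the other hand, both extension classes are multiples of $b$, so $g$ acts trivially on $\Phi(M)$. Compare (2.1) with the corresponding sequence for $P$, in which $g-1$ replaces $h-1$. Restriction from $\hat H^*(P;M\otimes K_1)$ to $\hat H^*(E;M\otimes K_1)$ is bijective in even degrees. In odd degrees it is multiplication by $1+g=0$. Since $d$ commutes with restriction, $\Theta=0$, a contradiction. ∎

*Proof of Theorem 2.1.* Proposition 2.5 covers failure at an odd prime. If the condition fails at two, a Sylow $2$-subgroup is noncyclic of order at least eight. It then contains a noncyclic subgroup of order eight: either it contains a four-group, or it is generalized quaternion. The four noncyclic groups of order eight are covered by Propositions 2.3 and 2.7. ∎

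## 3. Actions on Kirchberg algebras

Topological $K$-theory is a functor from $C^*$-algebras to $KU$-modules. So if $G$ acts on a $C^*$-algebra $A$ with $K_1(A)=0$, the module $K_0(A)$ has a lift. The following is a converse.

**Proposition 3.1.** *Let $M_0$ and $M_1$ be countable modules with lifts $X_0$ and $X_1$. Then $G$ acts on a stable UCT Kirchberg algebra $A$ with $K_i(A)\cong M_i$ as modules. If $m\in M_0^G$ comes from a map $ku\to X_0$, then $m$ is the class of a nonzero invariant projection in a suitable such $A$.*

*Proof.* By [5], the equivariant Kasparov category of separable algebras is the homotopy category of a stable $\infty$-category with countable colimits. $K$-theory gives an exact functor $U$ from it to $KU$-modules with $G$-action, and $U$ preserves countable sums.

Let $\mathcal L$ be the subcategory generated by $C(G)$ under shifts, cones and countable sums. The object $U(C(G))$ is the free module $KU[G]$, and $KK^G_*(C(G),B)=K_*(B)$. It follows that $U$ is bijective on morphisms out of objects of $\mathcal L$. A $KU$-module with $G$-action and countable homotopy groups is built from countably many free cells. Hence it is $U(B)$ for some $B\in\mathcal L$.

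Choose $B\in\mathcal L$ with $U(B)=(X_0\oplus\Sigma X_1)[u^{-1}]$. Given $m$, choose also $B'\in\mathcal L$ with $U(B')=KU$. There are maps $\mathbb C\leftarrow B'\to B$ realizing the identity of $KU$ and $m$. Replace $B$ by their pushout. This does not change $U(B)$, and $m$ now comes from $KK^G(\mathbb C,B)$.

The object $B$ lies in the equivariant bootstrap class. By [8, Theorem 3.10], it is $KK^G$-equivalent to an action on a separable type I algebra. By [16, Theorem 2.1], every action on a separable nuclear algebra is $KK^G$-equivalent to a pointwise outer action on a stable Kirchberg algebra. This gives $A$, and $A$ satisfies the UCT.

Since the action is outer, $A\rtimes G$ is simple and purely infinite [14]. The fixed point algebra $A^G$ is a full corner of it. By the Green–Julg theorem, $KK^G(\mathbb C,A)=K_0(A^G)$. Every element of this group is the class of a nonzero projection in $A^G$. ∎

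**Theorem 3.2.** *For a finite group $G$, the following are equivalent.*

1. *For every UCT Kirchberg algebra $A$, every action of $G$ on $K_*(A)$, fixing $[1_A]$ if $A$ is unital, is induced by an action of $G$ on $A$.*
2. *Every $G$-lattice is isomorphic to $K_0(A)$ for an action of $G$ on some $C^*$-algebra $A$ with $K_1(A)=0$.*
3. *For each prime $p$, a Sylow $p$-subgroup of $G$ is cyclic, or is a copy of $C_p\times C_p$ on which its normalizer acts with determinant one.*

*Proof.* Every lattice is, as an abelian group, the $K_0$-group of a stable UCT Kirchberg algebra with $K_1=0$. So (1) implies (2). Theorem 2.1 shows that (2) implies (3).

Assume (3). Theorem 1.3 and Proposition 3.1 realize the given modules by an action on a stable UCT Kirchberg algebra. In the unital case, pass to the corner cut out by an invariant projection representing $[1_A]$. By the Kirchberg–Phillips theorem [17], the resulting identification of $K$-theory is induced by an isomorphism with $A$. Transport the action along it. ∎

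**Corollary 3.3.** *If $G$ is not admissible, there are a simple unital AF algebra $A$ and an action of $G$ on $(K_0(A),K_0(A)^+,[1_A])$ that is not induced by an action on $A$.*

*Proof.* Let $M$ be a lattice with no lift. Order $\mathbb Q\oplus M$ strictly by its first coordinate, with order unit $(1,0)$. This is a simple dimension group with an action of $G$. Let $A$ be the corresponding AF algebra.

An action on $A$ inducing the given one would provide a lift $X$ of $\mathbb Q\oplus M$. Rational lifts are determined by their homotopy, so the projection onto $\mathbb Q$ lifts to a map $X\to ku\otimes\mathbb Q$. Its fibre would be a lift of $M$. ∎

**Corollary 3.4.** *Let $A$ be the stable UCT Kirchberg algebra with $K_0(A)=\mathbb Z^4$ and $K_1(A)=0$. Then the surjection $\operatorname{Aut}(A)\to GL_4(\mathbb Z)$ does not split.*

*Proof.* By the proof of Proposition 2.3, the action of $Q_8$ on the Hurwitz order has no lift. ∎

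**Example 3.5.** The determinant condition is automatic at $p=2$. Thus every action of $C_2\times C_2$, $A_4$ or $A_5$ on the $K$-theory of a UCT Kirchberg algebra lifts. A finite abelian group has this property exactly when each of its primary components is cyclic or has order $p^2$. The smallest groups without the property are the four noncyclic groups of order eight. The property is not determined by the Sylow subgroups alone: $C_3\times C_6$ has it, while $C_3\times S_3$ does not.
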